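# The Gaussian phase of the isoperimetric problem for product measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the infinite-dimensional isoperimetric profile exactly, on intervals of volumes, for the logistic measure, the exponential measure and the cube. On these intervals it equals the Gaussian profile multiplied by the square root of the spectral gap. As a consequence, the optimal constant in the Bobkov–Houdré tensorization theorem for Cheeger's inequality is $1/\sqrt{2\pi}$. The proof adds one Gaussian factor to the product and shows, by second variation, that minimizers in the enlarged space depend only on that factor.

## 1. Introduction

Let $m$ be a Borel probability measure on a separable metric space, and write $A_r=\{x:d(x,A)<r\}$. Define
$$m^+(A)=\liminf_{r\downarrow0}\frac{m(A_r)-m(A)}r,\qquad I_m(t)=\inf_{m(A)=t}m^+(A),\qquad h(m)=\inf_{0<t<1}\frac{I_m(t)}{\min(t,1-t)}.$$
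Products carry the $\ell^2$ product metric. The *infinite-dimensional profile* of $\mu$ is $I_{\mu^\infty}=\inf_n I_{\mu^n}$. Let $\Phi$ be the standard normal distribution function and $G=\Phi'\circ\Phi^{-1}$ the Gaussian profile.

For a log-concave $\mu$ on $\mathbb R$ with spectral gap $\lambda_\mu$,
$$I_{\mu^\infty}\le I_\mu\qquad\text{and}\qquad I_{\mu^\infty}\le\sqrt{\lambda_\mu}\,G. \tag{1}$$
The first bound comes from sets depending on one coordinate. The second comes from the sets $\{\sum_i g(x_i)\le s\sqrt n\}$, where $g$ is nearly extremal for the Poincaré inequality. We call the set of volumes where the second bound is an equality the *Gaussian phase*.

### Previous results

**Exact values.** The Gaussian case is the theorem of Borell and Sudakov–Tsirelson. Barthe [Ba1] showed that $I_{\mu^\infty}(t)=I_\mu(t)$ if a multiple of $G$ touches $I_\mu$ from below at $t$. Yu [Y2] recently extended this equality to a neighbourhood of such points. In all these cases a set depending on one factor is optimal. To my knowledge, no point of the Gaussian phase in $(0,1)$ was known for any non-Gaussian log-concave measure on $\mathbb R$.

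**The logistic and exponential measures.** Bobkov and Houdré [BH] proved
$$h(m_1\otimes\dots\otimes m_n)\ge\frac1{2\sqrt6}\min_i h(m_i).$$
Barthe, Bianchini and Colesanti [BBC] studied the logistic measure $d\ell=e^x(1+e^x)^{-2}dx$, for which $I_\ell(t)=t(1-t)$. They proved $\lambda_\ell=1/4$ and
$$0.2256\,t(1-t)\le I_{\ell^\infty}(t)\le\min\Big\{t(1-t),\ \tfrac{\sqrt3}{\pi}G(t)\Big\}.$$
The Buser-type inequality $h^2\ge\lambda/\pi$ of De Ponti and Mondino [DM] gives $I_{\ell^\infty}(1/2)\ge0.141$. We show that the true value is $1/(2\sqrt{2\pi})=0.1994\ldots$ No Buser-type inequality valid for all log-concave measures can reach it, since an interval has $h^2=4\lambda/\pi^2<2\lambda/\pi$.

**The cube.** Let $U$ be the uniform measure on $[0,1]$. Glaudo [Gl] proved $I_{U^\infty}>\sqrt{2\pi}\,G$ on $(0,1)\setminus\{1/2\}$. Yu [Y1] proved $I_{U^\infty}(t)\sim\pi G(t)$ as $t\to0$. His conjectured formula for $I_{U^\infty}$ [Y2, §1.2] predicts exact equality for $t\le0.0158\ldots$

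### New results

**Theorem A.** For the logistic measure,
$$I_{\ell^\infty}(t)=\tfrac12G(t)\qquad\text{for }0.36\le t\le0.64 .$$
Moreover, $I_{\ell^\infty}\ge\sqrt{2/\pi}\,I_\ell$ on $[0,1]$, with equality at $1/2$, and $I_{\ell^\infty}(t)/I_\ell(t)\to1$ as $t\to0$.

This determines the optimal constant in [BBC, Theorem 4.5]. Since $G(t)/t\to\infty$ as $t\to0$, the formula $\frac12G$ fails for small volumes, so the profile has a phase transition.

**Corollary B.** For arbitrary separable metric probability spaces,
$$h(m_1\otimes\dots\otimes m_n)\ge\frac1{\sqrt{2\pi}}\min_i h(m_i),$$
and the constant is optimal. If $\mu$ has density $\frac12e^{-|x|}$ or $e^{-x}\mathbf 1_{x>0}$, then $I_{\mu^\infty}=\frac12G$ on $[0.36,0.64]$.

**Theorem C.** There is a universal $t_0>0$ such that, for every $n$, every Borel set $A\subset[0,1]^n$ of volume $t\le t_0$ has relative boundary measure at least $\pi G(t)$. Consequently
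$$I_{U^\infty}(t)=\pi G(t)\qquad\text{for }0\le t\le t_0 .$$

This proves the Gaussian branch of Yu's conjecture on an initial interval. Our $t_0$ is far smaller than the conjectured threshold.

At volume $1/2$ there is also a general criterion.

**Theorem D.** Let $d\mu=e^{-V}dx$ be a probability measure with $V$ smooth and convex on $\mathbb R$. Suppose that a bounded nondecreasing $C^1$ function $T$ satisfies
$$V''+V'T-T'-T^2\ge\lambda>0. \tag{2}$$
Then $I_{\mu^\infty}(1/2)\ge\sqrt{\lambda/(2\pi)}$. If $\lambda\ge\lambda_\mu$, then $\lambda=\lambda_\mu$ and equality holds.

If $g''-V'g'=-\lambda g$ and $g'>0$, then $T=g''/g'$ gives equality in (2). So the hypothesis says essentially that the first eigenfunction has a log-convex derivative.

For example, let $d\mu\propto(\cosh x)^{-a}dx$.

- For $0<a\le2$, take $T=\frac a2\tanh$ and $\lambda=a^2/4$. The test functions $e^{cx}$ with $c\uparrow a/2$ show that $\lambda_\mu\le\lambda$.
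- For $a>2$, take $T=\tanh$ and $\lambda=a-1$. The test function $\sinh$ shows that $\lambda_\mu\le\lambda$.

Thus $I_{\mu^\infty}(1/2)$ is determined for this whole family, which interpolates, after scaling, between the exponential and Gaussian measures.

### Method

We add a Gaussian factor with the same spectral gap as $\mu$. In the enlarged space, an actual half-space attains the second bound in (1). Stability then gives an upper bound for the total curvature of any minimizer (Lemma 4). A first-variation identity, applied one coordinate at a time, gives a lower bound (Lemma 5). Showing that the two bounds conflict reduces to an inequality in two real variables, independent of $n$.

Lemma 4 combines the stability test for cylinders in [BBC, Theorem 3.4] with the use of translations in Gaussian space in [MR, BBJ]. The second-order comparison in Section 5 is a form of the classical differential inequality for isoperimetric profiles; see [SZ, Mi].

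## 2. Two standard facts

Both lemmas are known; see [Y2, §1.2] for the first and [Ba2, Ro] for the second. We include short proofs.

**Lemma 1.** If $\mu$ is an absolutely continuous log-concave probability measure on $\mathbb R$, then $I_{\mu^\infty}\le\sqrt{\lambda_\mu}\,G$.

*Proof.* Each $I_{\mu^n}$ is concave on $(0,1)$ [Mi]. Hence $I_{\mu^\infty}$ is concave and continuous there.

Let $g$ be smooth, bounded and Lipschitz, with mean $0$ and variance $1$, and put $S_n=n^{-1/2}\sum_i g(x_i)$. The coarea inequality [BH] gives
$$\int_a^b I_{\mu^\infty}\big(\mu^n\{S_n<s\}\big)\,ds\le\int_{\{a\le S_n\le b\}}|\nabla S_n|\,d\mu^n .$$
The central limit theorem and the law of large numbers yield
$$\int_a^b I_{\mu^\infty}(\Phi(s))\,ds\le\|g'\|_{L^2(\mu)}\big(\Phi(b)-\Phi(a)\big).$$
Divide by $b-a$, let $b\downarrow a$, and take the infimum over $g$. ∎

**Lemma 2.** If $I_{m_i}(t)\ge t(1-t)$ for all $i$ and $t$, then $I_{m_1\otimes\dots\otimes m_n}\ge I_{\ell^n}$.

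*Proof.* Let $L$ be the logistic distribution function, and suppose $I_m(t)\ge t(1-t)$ on a space $X$. For $B\subset X$, the nondecreasing function $v(r)=m(B_r)$ satisfies $v'\ge v(1-v)$ almost everywhere. Therefore
$$m(B_r)\ge L\big(L^{-1}(m(B))+r\big).$$

Let $(Z,m')$ be another space. For a Borel set $A\subset X\times Z$ with fibres $A^z$, put
$$A^*=\{(s,z)\in\mathbb R\times Z:L(s)<m(A^z)\}.$$
Then $(\ell\otimes m')(A^*)=(m\otimes m')(A)$.

Suppose $(s,z)$ is at distance less than $r$ from $(s',z')\in A^*$. Set $\rho=(r^2-d(z,z')^2)^{1/2}>|s-s'|$. Then $(A_r)^z\supset(A^{z'})_\rho$, and the latter set has measure at least $L(s'+\rho)>L(s)$. Thus $(A^*)_r\subset(A_r)^*$, which gives $I_{m\otimes m'}\ge I_{\ell\otimes m'}$. Now replace the factors one at a time. ∎

## 3. Minimizers in the presence of a Gaussian factor

Let $(Y,\mu)$ be either $\mathbb R$ with a probability density $e^{-V}$, where $V$ is smooth and convex, or $\mathbb T=\mathbb R/2\pi\mathbb Z$ with the uniform probability measure and $V$ constant. For $\kappa>0$, let $M_\kappa$ be the space $\mathbb R\times Y^n$ with the probability measure
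$$dm=e^{-W}dx,\qquad W=\tfrac12\kappa^2x_0^2+\sum_{i=1}^nV(x_i)+\text{const}.$$

Write $P$ for the weighted De Giorgi perimeter. Since $P(\mathbb R\times A)\le(\mu^n)^+(A)$, lower bounds for $P$ give lower bounds for $I_{\mu^n}$. The perimeter is lower semicontinuous in $L^1(m)$. Since $m$ is finite, every sequence of sets with bounded perimeter has a subsequence converging in $L^1(m)$.

Throughout this section, $E$ minimizes $P$ among sets of its measure, and $0<m(E)<1$. We use the following standard facts.

**Regularity** [Mo, RCBM]. The boundary of $E$ consists of a smooth hypersurface $\Sigma$ and a closed singular set of Hausdorff dimension at most $n-7$, empty if $n<7$. Let $\nu=(\nu_0,\dots,\nu_n)$ be the outer normal and $\sigma=e^{-W}\mathcal H^n|_\Sigma$. Then $P(E)=\sigma(\Sigma)$, and
$$H=\operatorname{div}_\Sigma\nu-\langle DW,\nu\rangle$$
is constant.

In the rest of the paper, $\nabla$ is the gradient on $\Sigma$ and unmarked integrals are against $\sigma$. Put
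$$q_0=|\nabla\nu_0|^2+\kappa^2\nu_0^2,\qquad q_i=|\nabla\nu_i|^2+V''(x_i)\nu_i^2\quad(i\ge1),\qquad q=\sum_{i=0}^nq_i .$$
Thus $q=|\mathrm{II}|^2+D^2W(\nu,\nu)\ge0$.

**Variations** [RCBM, §3]. For $\phi\in C_c^\infty(\Sigma)$, move $E$ by the flow of a compactly supported extension of $\phi\nu$ that vanishes near the singular set. At time zero, the volume $v$ and perimeter $p$ satisfy
$$v'=\int\phi,\qquad p'=Hv',\qquad p''-Hv''=Q(\phi):=\int\big(|\nabla\phi|^2-q\phi^2\big). \tag{3}$$
Moreover, $Q(\phi)\ge0$ whenever $\int\phi=0$.

**Cutoffs** (compare [SZ]). There are $\chi_j\in C_c^\infty(\Sigma)$ with
$$0\le\chi_j\le1,\qquad\chi_j\to1\text{ pointwise},\qquad\int|\nabla\chi_j|^2\to0 .$$
At infinity, use cutoffs with uniformly small gradient and the finiteness of $\sigma(\Sigma)$. A compact part of the singular set can be covered by balls with $\sum r_k^{n-2}$ arbitrarily small. By the local area bound $\sigma(B_r)\le Cr^n$ for minimizers, cutting these balls off costs at most $C\sum r_k^{n-2}$.

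Let $\mathcal D$ be the space of bounded smooth functions $w$ on $\Sigma$ with $\int|\nabla w|^2<\infty$.

**Lemma 3.** We have $\int q<\infty$, so each $\nu_i$ belongs to $\mathcal D$. Also, $Q(w)\ge0$ for every $w\in\mathcal D$ with $\int w=0$.

*Proof.* Fix $\psi\in C_c^\infty(\Sigma)$ with $\int\psi=1$. For $w\in\mathcal D$, the function $w_j=\chi_jw-(\int\chi_jw)\psi$ has mean zero, so $Q(w_j)\ge0$.

For $w=1$, the energies $\int|\nabla w_j|^2$ are bounded and $w_j\to1$ off the support of $\psi$. Fatou's lemma gives $\int q<\infty$. If $\int w=0$, dominated convergence now gives $Q(w_j)\to Q(w)$. ∎

In particular, $Q$ is not negative definite on any two-dimensional subspace of $\mathcal D$.

**Lemma 4.** $\displaystyle\int q\le\kappa^2P(E)$.

*Proof.* Suppose first that $\nu_0\equiv0$. Then $E$ is a cylinder in the $x_0$ direction, $\sigma$ is a product measure with a Gaussian factor, and $q$ does not depend on $x_0$. Apply Lemma 3 to $R\tanh(x_0/R)$ and let $R\to\infty$. This gives $P(E)-\kappa^{-2}\int q\ge0$.

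Now suppose that $\nu_0\not\equiv0$. Codazzi's equation gives
$$\Delta_\Sigma\nu=-|\mathrm{II}|^2\nu+\nabla(\operatorname{div}_\Sigma\nu).$$
Substitute $\operatorname{div}_\Sigma\nu=H+\langle DW,\nu\rangle$ and take the $e_0$ component:
$$\Delta_\Sigma\nu_0-\langle DW,\nabla\nu_0\rangle+q\nu_0=\kappa^2\nu_0 .$$
Multiply by $\chi_jw$, integrate by parts and let $j\to\infty$. For the bilinear form of $Q$ we obtain
$$Q(\nu_0,w)=-\kappa^2\int\nu_0w\qquad(w\in\mathcal D).$$

Write $1=c\nu_0+w$ with $\int\nu_0w=0$. Then $Q(\nu_0)<0$ and $Q(\nu_0,w)=0$, so $Q(w)\ge0$. Hence
$$-\int q=Q(1)=-\kappa^2\int(c\nu_0)^2+Q(w)\ge-\kappa^2P(E).\qquad∎$$

For a function $F(x,u)$ with $x\in Y$ and $|u|\le1$, define
$$\mathcal R[F]=V''(x)u^2+(1-u^2)\big(F_x-\tfrac14F_u^2\big)-\big(V'(x)+Hu\big)F. \tag{4}$$
Call $F$ *admissible* if it is $C^1$ on $O\times[-1,1]$ for an open set $O\subset Y$ and the following hold:

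- For each $i\ge1$, we have $x_i\in O$ almost everywhere on $\Sigma$, and $F(x_i,\nu_i)$ extends to a $C^1$ function on $\Sigma$.
- $\mathcal R[F]\ge0$, and $F^2\le C(1+\mathcal R[F])$ for some constant $C$.

Every bounded $C^1$ function on $Y\times[-1,1]$ with $\mathcal R[F]\ge0$ is admissible.

**Lemma 5.** If $F$ is admissible, then $\int q_i\ge\int\mathcal R[F](x_i,\nu_i)$ for every $i\ge1$.

*Proof.* For a compactly supported $C^1$ vector field $X$ along $\Sigma$, the divergence theorem gives
$$\int\big(\operatorname{div}_\Sigma X-\langle DW,X\rangle-H\langle X,\nu\rangle\big)=0 .$$
Take $X=\chi_j^2F(x_i,\nu_i)e_i$. The tangential part $e_i^\top$ of $e_i$ has squared length $1-\nu_i^2$. Thus
$$0=\int\chi_j^2\Big[(1-\nu_i^2)F_x+F_u\langle\nabla\nu_i,e_i^\top\rangle-(V'+H\nu_i)F\Big]+2\int\chi_jF\langle\nabla\chi_j,e_i\rangle .$$
Add $\int\chi_j^2q_i$ to both sides and complete the square:
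$$\int\chi_j^2q_i=\int\chi_j^2\Big(\mathcal R[F]+\big|\nabla\nu_i+\tfrac12F_ue_i^\top\big|^2\Big)+2\int\chi_jF\langle\nabla\chi_j,e_i\rangle .$$
The last term is at most
$$2\|\nabla\chi_j\|_2\Big(C\int\chi_j^2(1+\mathcal R[F])\Big)^{1/2}$$
in absolute value. Hence $\int\chi_j^2\mathcal R[F]$ stays bounded and the last term tends to zero. Fatou's lemma concludes the proof. ∎

**Proposition 6.** Suppose an admissible $F$ satisfies $\mathcal R[F](x,u)>\kappa^2u^2$ whenever $u\ne0$. Then $E$ depends only on $x_0$, and $P(E)\ge\kappa G(m(E))$.

*Proof.* Since $q_0\ge\kappa^2\nu_0^2$ and $|\nu|=1$, Lemmas 4 and 5 give
$$0\ge\int(q-\kappa^2)\ge\sum_{i=1}^n\int\big(\mathcal R[F](x_i,\nu_i)-\kappa^2\nu_i^2\big).$$
So $\nu_i\equiv0$ for $i\ge1$, and the distributional derivatives $\partial_i\mathbf 1_E$ vanish. Apply the one-dimensional Gaussian isoperimetric inequality. ∎

To use Proposition 6 we must control $H$. We do so by penalizing the volume.

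## 4. Proof of Theorem D

Rescale so that $\lambda=1$. For $F=-T(x)u^2$, formula (4) and assumption (2) give
$$\mathcal R[F]=u^2\Big[V''+V'T-T'-T^2+T'u^2+\big(Tu+\tfrac H2\big)^2-\tfrac{H^2}4\Big]\ge\Big(1-\frac{H^2}4\Big)u^2. \tag{5}$$
To compensate for the loss $H^2/4$, we let the variance of the Gaussian factor depend on the volume.

For $E\subset M_1$, set
$$P_\kappa(E)=\int_{\partial^*E}\big(\kappa^2\nu_0^2+\nu_1^2+\dots+\nu_n^2\big)^{1/2}\,d\sigma .$$
For $\kappa>0$ this is the perimeter in $M_\kappa$ of the image of $E$ under $x_0\mapsto x_0/\kappa$. It satisfies $0\le\partial_\kappa P_\kappa\le P_\kappa/\kappa$.

Fix $\theta\in(0,1)$. For $t=\Phi(s)$ with $|s|\le\pi/2$, put $\kappa(t)=\theta\cos s$. On sets whose measure $t=m(E)$ lies in this range, consider
$$\mathcal F(E)=P_{\kappa(t)}(E)-\kappa(t)G(t).$$
We claim that $\mathcal F\ge0$.

Suppose not. Along a minimizing sequence, $\kappa(t)$ stays away from zero, so the perimeters are bounded. Compactness and lower semicontinuity give a minimizer $E$ with $\mathcal F(E)<0$ and $|s|<\pi/2$. Its image in $M_{\kappa(t)}$ minimizes perimeter at fixed volume. Let $H$ be the constant of Section 3 for this image.

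A variation with $v'\ne0$ gives
$$H=\kappa G'+\kappa'\big(G-\partial_\kappa P_\kappa(E)\big).$$
Here $0\le\partial_\kappa P_\kappa(E)\le P_\kappa(E)/\kappa<G$. Also $G'=-s$ and $\kappa'G=-\theta\sin s$. Therefore
$$|H|\le|s|\cos s+|\sin s|\le2|\sin s|,$$
and so $1-H^2/4\ge\cos^2s>\kappa^2$. By (5) and Proposition 6, $\mathcal F(E)\ge0$. This contradiction proves the claim.

Apply the claim to $E=\mathbb R\times A$ with $\mu^n(A)=1/2$, and let $\theta\uparrow1$. We get $I_{\mu^n}(1/2)\ge G(1/2)=1/\sqrt{2\pi}$. The equality statement follows from Lemma 1. ∎

## 5. Proofs of Theorem A and Corollary B

Let $\mu$ be the image of $\ell$ under $x\mapsto x/2$. Then $I_{\mu^n}=2I_{\ell^n}$. With $T=\tanh x$,
$$V'=2T,\qquad V''=2(1-T^2).$$
Thus (2) holds with $\lambda=1$, and (5) is available. For small $|H|$ we can remove the loss in (5) entirely.

**Lemma 7.** If $|H|\le1/2$, then $F=-T\,(u^2+u^4/4)-Hu^3$ satisfies $\mathcal R[F]>u^2$ for $u\ne0$.

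*Proof.* Put $y=u^2$. Expanding (4) gives $\mathcal R[F]=y+\frac14y^2S$, where
$$S=3+y+(9y-5)H^2+(y^2+2y-1)T^2+(7+6y)THu .$$
Let $w=|u|>0$, and set
$$\alpha=\frac{9y-5}4,\qquad\beta=y^2+2y-1,\qquad\gamma=\frac{w(7+6y)}4 .$$
We have $\alpha\le y$ and $\beta\le2y$. Also $\gamma>2y$, because $7+6w^2>8w$. So $\alpha-\gamma$ and $\beta-\gamma$ are negative.

Using $4|TH|\le4H^2+T^2$, and then $4H^2\le1$ and $T^2<1$, we get
$$S\ge3+y+(\alpha-\gamma)4H^2+(\beta-\gamma)T^2>3+y+\alpha+\beta-2\gamma .$$
The last expression equals
$$\tfrac14\big(4w^4-12w^3+21w^2-14w+3\big)=\tfrac14(2w-1)^2(w^2-2w+3)\ge0.\qquad∎$$

### The barrier

Let $t_1=0.36$. Then $G(t_1)/t_1=1.0392\ldots$ and $G'(t_1)=0.358\ldots$ The function
$$r(\eta)=\frac32\Big(\eta+\frac1{2+\eta}\Big)$$
is increasing on $[0,1]$, with $r(0.245)<1.036$ and $r(0.25)>1.041$. So there is $\eta_1\in(0.245,0.25)$ with $r(\eta_1)=G(t_1)/t_1$. Put
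$$K=\frac{t_1}{(1-\eta_1)^2(2+\eta_1)}>0.28 .$$

Define $b$ on $[0,t_1]$ parametrically by
$$t=K(1-\eta)^2(2+\eta),\qquad b=\tfrac32K(1-\eta^2)^2,\qquad\eta_1\le\eta\le1 .$$
On $(0,t_1)$, direct calculation gives
$$b/t=r(\eta),\qquad b'=2\eta,\qquad -bb''=1-\tfrac14b'^2>0. \tag{6}$$
Set $b=G$ on $[t_1,1/2]$, and extend $b$ by $b(1-t)=b(t)$. Then $b$ is continuous and vanishes at $0$ and $1$. At every point of $[t_1,1/2]$, its one-sided derivatives lie in $[0,1/2]$.

**Claim.** In $M_1$, every set satisfies $P(E)\ge b(m(E))$.

Suppose not, and let $E$ minimize $P(E)-b(m(E))$. Its volume $t$ lies in $(0,1)$, and $P(E)<b(t)$. Passing to the complement, we may assume $t\le1/2$. The set $E$ minimizes perimeter at its volume, so Section 3 applies. First variation gives $b'(t+)\le H\le b'(t-)$.

If $t\ge t_1$, then $0\le H\le1/2$. Lemma 7 and Proposition 6 give $P(E)\ge G(t)=b(t)$, a contradiction.

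If $t<t_1$, then $H=b'(t)\in(0,2)$. Second variation and (3) give
$$Q(\phi)\ge b''(t)\Big(\int\phi\Big)^2\qquad\text{for all }\phi\in C_c^\infty(\Sigma).$$
Take $\phi=\chi_j$ and let $j\to\infty$. By (6),
$$\frac1{P(E)}\int q\le-b''(t)P(E)<-b''(t)b(t)=1-\frac{H^2}4 .$$
But (5), Lemma 5 and $q_0\ge\nu_0^2$ give $\int q\ge(1-H^2/4)P(E)$. This contradiction proves the claim.

### Proof of Theorem A

The claim gives $I_{\ell^\infty}\ge b/2$. Together with Lemma 1 and $\lambda_\ell=1/4$, this proves $I_{\ell^\infty}=G/2$ on $[0.36,0.64]$. Since $r(1)=2$ and $I_{\ell^\infty}\le I_\ell$, it also proves the limit at $t=0$.

It remains to show that $b(t)\ge c\,t(1-t)$, where $c=\sqrt{8/\pi}<1.6$. By symmetry we may assume $t\le1/2$.

The function $G-c\,t(1-t)$ vanishes at $0$ and $1/2$, and has zero derivative at $1/2$. Its second derivative $2c-1/G$ changes sign exactly once on $(0,1/2)$, from negative to positive. It is therefore nonnegative, which handles $[t_1,1/2]$.

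On $(0,t_1]$, use the tangent-line bounds at $\eta=1/3$:
$$\frac1{2+\eta}\ge\frac{24-9\eta}{49},\qquad\eta^3\ge\frac\eta3-\frac2{27}.$$
Since $t=K(2-3\eta+\eta^3)$, $K>0.28$ and $\eta>0.245$, they give
$$r(\eta)+1.6\,t\ge1.597+0.029\,\eta>1.6 .$$
Hence $b(t)\ge1.6\,t(1-t)$ on this interval. ∎

### Proof of Corollary B

By scaling, it suffices to treat the case $h(m_i)\ge1$ for all $i$. Then $I_{m_i}(t)\ge t(1-t)$. Lemma 2 and Theorem A give
$$I_{m_1\otimes\dots\otimes m_n}(t)\ge\sqrt{2/\pi}\;t(1-t)\ge\frac{\min(t,1-t)}{\sqrt{2\pi}} .$$

Both exponential measures have Cheeger constant $1$ and spectral gap $1/4$. For either one, Lemmas 1 and 2 give $I_{\ell^\infty}\le I_{\mu^\infty}\le G/2$, so equality holds on $[0.36,0.64]$. In particular,
$$h(\mu^n)\le2I_{\mu^n}(1/2)\longrightarrow\frac1{\sqrt{2\pi}},$$
which proves optimality. ∎

## 6. Proof of Theorem C

The folding map $\mathbb T^n\to[0,\pi]^n$ is 1-Lipschitz and preserves the uniform probability measures. After scaling, it is therefore enough to prove $P(E)\ge G(m(E))$ for small $m(E)$ in $M_1=\mathbb R\times\mathbb T^n$. The matching upper bound is Lemma 1 with $\lambda_U=\pi^2$.

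The leading terms of the next function are suggested by the integrated $\Gamma_2$ proof of the logarithmic Sobolev inequality on the circle [EY].

**Lemma 8.** Let $Y=\mathbb T$ and $H\ge60$. For $x\notin\pi\mathbb Z$, put
$$f(u)=\frac{u(1-u^2)}{1+3u^2},\qquad F(x,u)=-f(u)^2\cot x-\frac H3u^3 .$$
Then $\mathcal R[F]\ge u^2+3u^4+\frac1{16}f(u)^4\cot^2x$.

*Proof.* Write $y=u^2$ and $k=-\cot x$, so that $k'=1+k^2$. Formula (4) gives
$$\mathcal R[F]=(1-y)f^2+(1-y)(1-f'^2)k^2f^2+Hkf\big[y(1-y)f'-uf\big]+\frac{1+3y}{12}H^2y^2 .$$
We have $f'=(1-6y-3y^2)/(1+3y)^2$. With $z=kf/(1+3y)^2$, this becomes
$$\begin{aligned}\mathcal R[F]={}&y-\frac{y^2(3+y)^2}{(1+3y)^2}+\frac{1+3y}{12}H^2y^2\\&+24y(1-y^2)(1+3y^2)z^2-3y^2(1-y)(3+y)Hz .\end{aligned}$$
The second term is at least $-9y^2$.

Split $24=23+1$ and complete the square in $z$ using the first part. Since $(3+y)^2\le9(1+y)$ and $81/92<8/9$, the loss is at most
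$$H^2y^2\,\frac{9y(1-y)(3+y)^2}{92(1+y)(1+3y^2)}\le H^2y^2\,\frac{8y(1-y)}{9(1+3y^2)}\le H^2y^2\Big(\frac y4+\frac2{25}\Big).$$
The last inequality is equivalent to $675y^3+1016y^2-575y+72\ge0$. By the bound $y^3\ge\frac3{25}y-\frac2{125}$, this cubic is at least $1016y^2-494y+61.2$, whose discriminant is negative.

Since $\frac1{12}-\frac2{25}=\frac1{300}$, we obtain
$$\mathcal R[F]\ge y+\Big(\frac{H^2}{300}-9\Big)y^2+y(1-y)z^2 .$$
Finally, $k^2f^4=y(1-y)^2(1+3y)^2z^2\le16y(1-y)z^2$. ∎

We now prove the theorem. The map $x\mapsto2\pi\Phi(x)$ is $\sqrt{2\pi}$-Lipschitz and sends the Gaussian measure to the uniform measure on $\mathbb T$. Gaussian isoperimetry therefore gives, in $M_1$,
$$P(E)\ge G(m(E))/\sqrt{2\pi}. \tag{7}$$

Choose $t_2\in(0,1/2)$ so small that
$$G'(t_2)\ge60\qquad\text{and}\qquad\delta:=G(t_2)/\sqrt{2\pi}-60t_2>0 .$$
On $[0,t_2]$, put $b(t)=\min\{G(t),\,\delta+60t\}$. All one-sided derivatives of $b$ are at least $60$, and $b=G$ on some interval $[0,t_0]$ with $0<t_0<t_2$. None of these choices depends on $n$.

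Let $E$ minimize $P(E)-b(m(E))$ among sets with $m(E)\le t_2$, and suppose the minimum is negative. By (7), the volume $t=m(E)$ lies in $(0,t_2)$.

Steiner symmetrization in a circle factor replaces each fibre by the centred arc of the same length. It preserves volume, does not increase perimeter [Ro, MHH], and preserves reflection symmetry in the other factors. We may therefore assume that $E$ is invariant under every reflection $x_i\mapsto-x_i$ with $i\ge1$. First variation gives $H\ge b'(t+)\ge60$.

We check that the function $F$ of Lemma 8 is admissible. At a point of $\Sigma$ with $x_i\in\{0,\pi\}$, the reflection fixes the outer normal, so $\nu_i=0$. Thus $\Sigma$ meets these two mirrors transversally, in a set of measure zero, and $\nu_i/\sin x_i$ extends smoothly to $\Sigma$. Hence so does $F(x_i,\nu_i)$. Lemma 8 gives $\mathcal R[F]\ge0$ and $F^2\le C(1+\mathcal R[F])$.

Proposition 6 now yields $P(E)\ge G(t)\ge b(t)$, a contradiction. So $P(E)\ge G(m(E))$ whenever $m(E)\le t_0$. ∎

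## 7. Remarks

In the ranges of Theorems A and C, with $t>0$, the infimum defining the profile is not attained in any finite dimension. Indeed, if $A$ attained it, then after the scaling and unfolding above, $\mathbb R\times A$ would minimize the corresponding penalized functional. Proposition 6 would force this cylinder to depend only on $x_0$, which is impossible.

We have not found the endpoints of the Gaussian phases. The logistic profile outside $[0.36,0.64]$ and the full formula conjectured in [Y2] remain open.
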